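\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newcommand{\rn}{\mathbb R^n}
\newcommand{\Om}{\Omega}
\newcommand{\ball}{\mathrm{ball}}
\newcommand{\cm}{\mathcal M}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\avg}{\mathop{\rlap{$\mkern2mu-$}\!\int}\nolimits}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf A Geometric Criterion for Higher Order\\
Sobolev and Haj\l asz-Sobolev Extension
\footnotetext{{\it Mathematics Subject Classification:} 46E35.\endgraf
{\it Key words and phrases:} Sobolev extension domain, Haj\l asz-Sobolev space,
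Triebel-Lizorkin space, Bessel capacity, linear local connectivity,
bi-Lipschitz invariance.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13cm}\small
{\bf Abstract}\quad
Let $\Om\subset\rn$ be an arbitrary $W^{1,p}$-extension domain, $1<p<\infty$,
and let $s>1$. We prove that the extension property of $\Om$ passes from
smoothness $s-1$ to smoothness $s$ if and only if $\Om$ satisfies a geometric
condition: two parts of $\Om$ that are separated by a set of small Bessel
capacity have little contact in $\rn$. For $sp>n$ this condition is linear local
connectivity. Integer $s$ corresponds to the classical Sobolev spaces, and
noninteger $s$ to the restriction of the Triebel-Lizorkin space
$F^s_{p,\infty}(\rn)$ to $\Om$. It follows that being a $W^{k,p}$-extension
domain for all $k\le m$ is invariant under bi-Lipschitz maps, and that first
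order extension with the exponents $p,2p,\dots,mp$ implies $W^{m,p}$-extension.
\end{minipage}
\end{center}

\section{Introduction}\label{s1}

Throughout, $n\ge2$, $1<p<\infty$, and $\Om\subset\rn$ is a domain, bounded or
not. Given a function space $X$, we call $\Om$ an $X$-extension domain if
$X(\Om)$ coincides, with equivalent norms, with the restriction space
$X(\rn)|_\Om$. We write $W^{k,p}(\Om)$ for the Sobolev space of functions whose
derivatives of orders $0,\dots,k$ belong to $L^p(\Om)$.

Jones \cite{j81} proved that uniform domains are $W^{k,p}$-extension domains for
all $k$ and $p$. The converse fails, and it is a long-standing problem to
describe extension domains geometrically; see \cite[Problem 1.1]{sz16}. Most of
the known results concern $k=1$. Bounded simply connected planar
$W^{1,p}$-extension domains are characterized in \cite{j81} for $p=2$ (see also
the references there), in \cite{bk96,s10} for $p>2$, and in \cite{krz25} for
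$p<2$. For general domains there are necessary conditions, such as linear local
connectivity when $p=n$ \cite{gm85,k90} and the condition of \cite{grt22}, and
there are analytic criteria \cite{hkt08,giz22,mm26}. Haj\l asz, Koskela and
Tuominen \cite{hkt08} also showed that the class of $W^{1,p}$-extension domains
is bi-Lipschitz invariant. Their argument is confined to the first order, since a
bi-Lipschitz change of variables does not act on $W^{k,p}$ when $k\ge2$.

Much less is known for $k\ge2$. For $p>n$, Shvartsman \cite{s10} proved that a
weak cigar condition is sufficient for all orders, and Shvartsman and Zobin
\cite{sz16} proved its necessity for bounded simply connected planar domains. We
know of no geometric condition in the literature that is necessary and sufficient
for higher order extension without a topological assumption on $\Om$.

Zhou \cite{z10} studied the extension problem in a scale of spaces of smoothness
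at most one, built on the pointwise inequality of Haj\l asz \cite{h96}. We use
the following continuation of this scale to all orders.

\begin{defn}\label{d1.1}
(i) For $\sigma\in(0,1]$, the space $M^{\sigma,p}_\ball(\Om)$ consists of those
$u\in L^p(\Om)$ for which there is a nonnegative $g\in L^p(\Om)$ such that
\[
|u(x)-u(y)|\le|x-y|^\sigma[g(x)+g(y)]
\]
for all $x,y\in\Om$ outside a null set with
$|x-y|<\frac12\dist(x,\partial\Om)$. Its norm is $\|u\|_p+\inf\|g\|_p$.

(ii) For $s>1$, let $k=\lceil s\rceil$ and $\sigma=s-k+1\in(0,1]$. The space
$M^{s,p}_\ball(\Om)$ consists of those $u\in W^{k-1,p}(\Om)$ whose derivatives of
order $k-1$ belong to $M^{\sigma,p}_\ball(\Om)$, with the sum of the norms. We
write $M^{s,p}(\rn)$ for $M^{s,p}_\ball(\rn)$.
\end{defn}

If $s$ is an integer, then $M^{s,p}_\ball(\Om)=W^{s,p}(\Om)$ for every $\Om$; see
\cite{h96,ks08}. If $s$ is not an integer, then $M^{s,p}(\rn)$ is the
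Triebel-Lizorkin space $F^s_{p,\infty}(\rn)$; see \cite{y03} for $s<1$, and use
the description of $F^s_{p,\infty}$ by derivatives \cite{t83} for $s>1$. In the
latter case, to say that $\Om$ is an $M^{s,p}_\ball$-extension domain is to say
that $F^s_{p,\infty}(\rn)|_\Om$ has the intrinsic description
$M^{s,p}_\ball(\Om)$. For $s<1$ and $sp\ge n$, the homogeneous version of this
identity was related in \cite{z10} to linear local connectivity and to weak cigar
conditions.

The purpose of this paper is to find exactly what must be added to first order
extension in order to reach every higher order. The answer involves only subsets
of $\Om$, distances, volume, and the Bessel capacity $C_{s,p}$ of $\rn$, whose
definition is recalled in Section \ref{s2}.

\begin{defn}\label{d1.2}
Let $s>1$. A domain $\Om$ satisfies the {\it $(s,p)$-cut condition} if there is a
constant $C$ such that, for every ball $B$ of radius $r\le1$ centered in $\Om$
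and every open set $A\subset\Om$,
\begin{equation}\label{e1.1}
\int_{A\cap B}\int_{(\Om\setminus A)\cap B}
\frac{dy\,dz}{(|y-z|+\tau r)^{n+sp}}\le Cr^{n-sp},
\end{equation}
where $\tau\ge0$ is defined by
\[
\tau^{sp}=C_{s,p}(r^{-1}Z),\qquad Z=\Om\cap\partial A\cap2B.
\]
\end{defn}

Here $Z$ is the cut that separates $A$ from the rest of $\Om$, and the integral
measures the contact between the two parts across the complement of $\Om$. For
example, suppose that $\Om\cap2B$ consists of two wedges which meet, at a
positive angle, only along a $d$-dimensional plane through the center of $B$, and
that this plane lies outside $\Om$. If $A$ is one of the wedges, then $\tau=0$,
and the integral is finite precisely when $d<n-sp$. If the wedges are joined by
small openings, then the kernel is truncated at a scale determined by the
capacity of the openings.

Our main result is the following. Its necessity part is proved in Section
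\ref{s3} and its sufficiency part in Section \ref{s4}.

\begin{thm}\label{t1.1}
Let $s>1$, and let $\Om$ be both a $W^{1,p}$-extension domain and an
$M^{s-1,p}_\ball$-extension domain. Then $\Om$ is an $M^{s,p}_\ball$-extension
domain if and only if it satisfies the $(s,p)$-cut condition.
\end{thm}

When $sp>n$, capacity disappears from the condition. We say that $\Om$ has the
{\it local LLC(1) property} if there is $b\in(0,1)$ such that, for all $x\in\Om$
and $0<r\le1$, each point of $\Om\cap B(x,br)$ can be joined to $x$ by a curve in
$\Om\cap B(x,r)$. For a $W^{1,p}$-extension domain and $sp>n$, this property is
equivalent to the $(s,p)$-cut condition; see Proposition \ref{p5.1}. For the
classical spaces we obtain the following description.

\begin{cor}\label{c1.1}
Let $\Om\subset\rn$ be any domain and $m\ge2$ an integer.

{\rm(i)} $\Om$ is a $W^{k,p}$-extension domain for all $1\le k\le m$ if and only
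if it is a $W^{1,p}$-extension domain and satisfies the $(k,p)$-cut condition for
all $2\le k\le m$.

{\rm(ii)} $\Om$ is a $W^{k,p}$-extension domain for all $k\ge1$ if and only if it
is a $W^{1,p}$-extension domain, has the local LLC(1) property, and satisfies the
$(k,p)$-cut condition for the integers $2\le k\le n/p$.

{\rm(iii)} If $p>n/2$, and in particular for every $p\in(1,\infty)$ when $n=2$,
then $\Om$ is a $W^{k,p}$-extension domain for all $k\ge1$ if and only if it is a
$W^{1,p}$-extension domain with the local LLC(1) property.
\end{cor}

No derivatives occur in \eqref{e1.1}. This allows us to carry the invariance
theorem of \cite{hkt08} to all orders.

\begin{thm}\label{t1.2}
Let $m\ge1$, and let the domains $\Om,\Om'\subset\rn$ be bi-Lipschitz homeomorphic
with respect to the Euclidean distance. If $\Om$ is a $W^{k,p}$-extension domain
for all $1\le k\le m$, then so is $\Om'$.
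\end{thm}

The integral in \eqref{e1.1} depends on $s$ and $p$ mainly through their product.
This allows us to trade integrability for smoothness.

\begin{thm}\label{t1.3}
If $\Om$ is a $W^{1,q}$-extension domain for $q=p,2p,\dots,mp$, then it is a
$W^{m,p}$-extension domain. Consequently, $\Om$ is a $W^{k,p}$-extension domain
for all $k\ge1$ and all $p\in(1,\infty)$ if and only if it is a
$W^{1,p}$-extension domain for all $p\in(1,\infty)$.
\end{thm}

Thus, for $1<p<\infty$, Jones' notion of an extension domain for all Sobolev
spaces is a first order notion. Corollary \ref{c1.1} and Theorems \ref{t1.2} and
\ref{t1.3} are proved in Section \ref{s5}. We stress that first order extension
is an input in these results, and that we do not characterize extension of one
order in the absence of the lower ones. For $p=\infty$, Zobin \cite{z98} showed
that the latter situation does occur.

Finally, we indicate the idea of the proof. Under the hypotheses of Theorem
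\ref{t1.1}, the gradient of $u\in M^{s,p}_\ball(\Om)$ can be extended. The
remaining obstruction is that $u$, minus a polynomial, may be nearly constant
with different values on nearby parts of $\Om$. The cut condition, applied to
level sets, bounds the sum of these jumps over many consecutive scales by the
jump at the top scale and a capacity term. We use this estimate twice. The first
application shows that the sum over all scales grows at most linearly, and the
second shows that its essential part is bounded.

Several ideas come from earlier work. Testing extendability on sets goes back to
Burago and Maz'ya \cite{bm69} for $BV$; see also \cite{grt22}. We measure
oscillation by quantiles, as in Str\"omberg \cite{s79}, and Lemma \ref{l2.3} is a
truncation argument in the style of De Giorgi and Maz'ya. Lemma \ref{l3.1} adapts
an argument of Nguyen \cite{n06}. Averaging over $N$ scales to gain a factor
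$N^{1-p}$, which permits absorption, is a device of Keith and Zhong \cite{kz08}.

\section{Preliminaries}\label{s2}

For a ball $B$ we put $B_\Om=B\cap\Om$ and denote by $\lambda B$ its concentric
dilate. The symbol $\avg_E$ denotes the mean over $E$, and $\cm$ is the
Hardy-Littlewood maximal operator, applied to functions on $\Om$ after extending
them by zero. Given $s>0$, we always put $k=\lceil s\rceil$.

Let $G_s$ be the Bessel kernel. For any $Z\subset\rn$,
\[
C_{s,p}(Z)=\inf\{\|h\|_p^p:\ h\ge0,\ G_s*h\ge1\text{ on }Z\}.
\]
We use three standard facts from \cite{ah96}. First, the behavior of $G_s$ near
the origin gives
\begin{equation}\label{e2.1}
\sum_{j\ge0}2^{-js}\avg_{B(z,2^{-j})}h\ls G_s*h(z)\qquad(h\ge0).
\end{equation}
Second, if $sp>n$, then $C_{s,p}(Z)\sim1$ for all nonempty sets $Z$ of uniformly
bounded diameter. Third, if $\operatorname{diam}Z\le4$ and $\Phi:Z\to\rn$ is
$\Lambda$-Lipschitz, then
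\begin{equation}\label{e2.2}
C_{s,p}(\Phi(Z))\le C(n,s,p,\Lambda)\,C_{s,p}(Z).
\end{equation}
For $sp\le n$ this is \cite[Theorem 5.2.1]{ah96}, and for $sp>n$ it follows from
the second fact.

A domain is {\it regular} if $|B_\Om|\ge c|B|$ for all balls $B$ of radius at
most $1$ centered in $\Om$. Every $W^{1,p}$-extension domain is regular
\cite[Theorem 2]{hkt08}. If $\Om$ is regular, $B$ is such a ball and $P$ is a
polynomial of degree less than $k$, then the Remez inequality of \cite{bg73}
gives
\begin{equation}\label{e2.3}
\sup_B|P|\ls\avg_{B_\Om}|P|.
\end{equation}
The next lemma is due to Shvartsman \cite[Theorems 1.2 and 1.3]{s06}, who also
showed that the extension can be chosen to be linear.

\begin{lem}\label{l2.1}
Let $\Om$ be regular and $s>0$. For $u\in L^p(\Om)$ and $x\in\Om$ put
\[
u^\sharp(x)=\sup_{0<r\le1}r^{-s}\inf_{\deg P<k}\avg_{B_\Om(x,r)}|u-P|.
\]
Then $u\in M^{s,p}(\rn)|_\Om$ if and only if $u^\sharp\in L^p(\Om)$, and the norm
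of $u$ in this space is comparable to $\|u\|_p+\|u^\sharp\|_p$.
\end{lem}

We also need a well-known form of Taylor's formula. For a function $U$ with
$k-1$ weak derivatives, $T_yU$ denotes its Taylor polynomial of degree $k-1$ at
$y$, which is defined for almost every $y$.

\begin{lem}\label{l2.2}
Let $s>0$ and $U\in M^{s,p}(\rn)$. There is $g\ge0$ with
$\|g\|_p\ls\|U\|_{M^{s,p}(\rn)}$ such that, for almost every $y$ and all
$\rho>0$,
\[
\Big(\avg_{B(y,\rho)}|U-T_yU|^p\Big)^{1/p}\le\rho^sg(y).
\]
\end{lem}

\begin{proof}
Let first $k=1$, and let $g_0$ be a nearly optimal function for $U$ in
Definition \ref{d1.1}(i). The Sobolev-Poincar\'e inequality
\cite[Theorem 8.7]{h03}, for the metric $|x-y|^s$, provides $q\in(1,p)$ such that
\[
\inf_c\Big(\avg_{B(y,\rho)}|U-c|^p\Big)^{1/p}
\ls\rho^s\Big(\avg_{B(y,C\rho)}g_0^q\Big)^{1/q}.
\]
Summing over the radii $2^{-j}\rho$ at a Lebesgue point $y$ proves the lemma with
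$g=C[\cm(g_0^q)]^{1/q}$. If $k>1$, induction applied to $\nabla U$ bounds the
$L^p$ mean of $\nabla(U-T_yU)$ over $B(y,\rho)$ by $\rho^{s-1}g(y)$. The function
$U-T_yU$ has Lebesgue value $0$ at $y$, so the classical Poincar\'e inequality
and the same summation complete the proof.
\end{proof}

In the rest of this section $\Om$ is a $W^{1,p}$-extension domain. For a ball $B$
of radius $r\le1$ centered in $\Om$ and $f\in W^{1,p}(B_\Om)$, put
\[
D(f,B)=r\Big(\avg_{B_\Om}|\nabla f|^p\Big)^{1/p}.
\]
Multiplying $f$ by a cutoff function and extending the product, we find
$V\in W^{1,p}(\rn)$ such that
\begin{equation}\label{e2.4}
V=f\ \text{ on }(\tfrac34B)_\Om,\qquad
r^{1-n/p}\|\nabla V\|_p\ls D(f,B)+\Big(\avg_{B_\Om}|f|^p\Big)^{1/p}.
\end{equation}
Let $q=np/(n-1)$. The Sobolev-Poincar\'e inequality for $V$ on $\frac12B$,
together with regularity, gives
\begin{equation}\label{e2.5}
\Big(\avg_{(\frac12B)_\Om}|f|^q\Big)^{1/q}
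\ls D(f,B)+\Big(\avg_{B_\Om}|f|^p\Big)^{1/p}.
\end{equation}

For $\alpha\in(0,1/4]$ define the quantiles and the oscillation of $f$ by
\[
f^+(B)=\inf\{t:\ |\{f>t\}\cap B_\Om|\le\alpha|B_\Om|\},\qquad
f^-(B)=-(-f)^+(B),
\]
\[
\osc(f,B)=f^+(B)-f^-(B).
\]
The set $\{f>f^+(B)\}$ occupies at most the proportion $\alpha$ of $B_\Om$, and
the set $\{f\ge f^+(B)\}$ occupies at least this proportion. Symmetric statements
hold for $f^-(B)$. Hence $f^-(B)\le f\le f^+(B)$ on at least half of $B_\Om$, and
for every constant $c$,
\begin{equation}\label{e2.6}
\begin{split}
|f^\pm(B)-c|&\le\alpha^{-1}\avg_{B_\Om}|f-c|,\\
\osc(f,B)&\le\alpha^{-2}\avg_{B_\Om}\avg_{B_\Om}|f(y)-f(z)|\,dy\,dz.
\end{split}
\end{equation}
Quantiles commute with truncations and with the addition of constants. The point
of the next lemma is that the coefficient of $f^+(B)$ equals one, so that the
estimate can be iterated over any number of scales.

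\begin{lem}\label{l2.3}
There are $\alpha\in(0,1/4]$ and $C$ with the following property. Let $B$ and
$B'\subset\frac12B$ be balls centered in $\Om$, with radii $r\le1$ and
$r'\ge r/8$. Then, for all $f\in W^{1,p}(B_\Om)$,
\[
f^+(B')\le f^+(B)+CD(f,B).
\]
\end{lem}

\begin{proof}
Suppose that $a=f^+(B)<b=f^+(B')$, and put $v=\min\{(f-a)_+/(b-a),1\}$. Then
$v=1$ on a subset of $B'_\Om$ of measure $\gs\alpha r^n$, while $v\neq0$ on at
most the proportion $\alpha$ of $B_\Om$. By \eqref{e2.5},
\[
\alpha^{1/q}\ls\frac{D(f,B)}{b-a}+\alpha^{1/p},
\]
with a constant independent of $\alpha$. Since $q>p$, the last term can be
absorbed when $\alpha$ is small.
\end{proof}

We fix this $\alpha$ from now on. Next we show that a Poincar\'e inequality can
fail only near a hole of $\Om$.

\begin{lem}\label{l2.4}
There are $\rho_0\in(0,1)$ and $C$ with the following property. Let $B$ be a ball
of radius $r\le1/8$ centered in $\Om$ such that $\dist(y,\Om)<\rho_0r$ for all
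$y\in B$. Then $\osc(f,B)\le CD(f,8B)$ for all $f\in W^{1,p}((8B)_\Om)$.
\end{lem}

\begin{proof}
After a dilation, an affine change of $f$ and a truncation, we may assume that
$r=1$, $f^-(B)=0$, $f^+(B)=1$ and $0\le f\le1$. We must show that $D(f,8B)\gs1$,
so assume that $D(f,8B)\le1$. By \eqref{e2.4} there is $V$ with $V=f$ on
$(6B)_\Om$ and $\|\nabla V\|_p\ls1$.

Let $\theta=\alpha/8$. By Fubini's theorem there is $t\in[1/4,3/4]$ such that
$\{|f-t|<\theta\}$ occupies at most the proportion $\alpha$ of $(8B)_\Om$. Thus
$v=-|f-t|$ satisfies $v^+(8B)\le-\theta$.

Put $S=\{y\in B:|V(y)-t|<\theta/8\}$. The truncation of $V$ to the interval
$[t-\theta/8,t+\theta/8]$ takes each endpoint value on a subset of $B$ of measure
$\gs1$. The Poincar\'e inequality on $B$ therefore gives
$1\ls\int_S|\nabla V|\ls|S|^{1-1/p}$, so $|S|\gs1$. For a dyadic number
$\rho_0\le1/2$ we have
\[
\int_B\avg_{B(y,2\rho_0)}|V(w)-V(y)|\,dw\,dy\ls\rho_0 .
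\]
Hence the inner mean is $\ls\rho_0$ at some $y\in S$. By hypothesis there is
$z\in\Om\cap B(y,\rho_0)$, and regularity yields
\[
\avg_{B_\Om(z,\rho_0)}|f-t|\le\theta/8+C\rho_0\le\theta/4,
\]
provided that $\rho_0$ is small. Thus $v^+(B(z,\rho_0))\ge-\theta/2$. Applying
Lemma \ref{l2.3} along the balls $8B$, $B(z,2)$, $B(z,1),\dots,B(z,\rho_0)$, we
get $\theta/2\ls D(f,8B)$.
\end{proof}

We end with our conventions on constants. The letter $C$ and the constants
implicit in $\ls$, $\gs$ and $\sim$ may depend on $n,s,p$ and $\Om$. Dependence
on further parameters is shown by subscripts, as in $C_L$ or $C_{L,N}$. Such
constants may change from one occurrence to the next.

\section{Proof of Theorem \ref{t1.1}: necessity}\label{s3}

We first bound the contact between two level sets of a function on $\rn$.

\begin{lem}\label{l3.1}
Let $s\ge1$ and $U\in M^{s,p}(\rn)$. If $U=0$ on $E$ and $U=1$ on $F$, then
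\[
\int_E\int_F\frac{dy\,dz}{|y-z|^{n+sp}}\ls\|U\|^p_{M^{s,p}(\rn)}.
\]
\end{lem}

\begin{proof}
Weak derivatives vanish almost everywhere on level sets. Thus $T_zU=0$ for almost
every $z\in E$, and $T_yU=1$ for almost every $y\in F$. Let $g$ be as in Lemma
\ref{l2.2} and $\rho=|y-z|$. Since $B(z,\rho)\subset B(y,2\rho)$,
\[
1\le\avg_{B(z,\rho)}(|U|+|U-1|)\ls\rho^s[g(y)+g(z)].
\]
So $|y-z|\ge cg(y)^{-1/s}$ or $|y-z|\ge cg(z)^{-1/s}$. The integral of
$|y-z|^{-n-sp}$ over each of these two sets of pairs is at most $C\|g\|_p^p$.
\end{proof}

The next lemma turns a cut of small capacity into a test function. It holds in
any domain.

\begin{lem}\label{l3.2}
Let $s>1$. There is $c_0\in(0,1)$ with the following property. Let $B,r,A,Z,\tau$
be as in Definition \ref{d1.2}, and let $\tau<\tau'\le c_0$. Then there are a set
$F\subset A\cap B$ with $|(A\cap B)\setminus F|\ls(\tau')^{sp}r^n$ and a function
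$v$ such that $v=1$ on $F$, $v=0$ on $\Om\setminus A$, and
\[
\|v\|^p_{M^{s,p}_\ball(\Om)}+\|v\|^{sp}_{W^{1,sp}(\Om)}\ls r^{n-sp}.
\]
\end{lem}

\begin{proof}
Since $r\le1$, it suffices by dilation to treat $r=1$, with constants independent
of $\Om$. Choose $h\ge0$ such that $\|h\|_p^p\le(\tau')^{sp}$ and $U=G_s*h\ge1$
on $Z$. If $sp>n$ and $c_0$ is small, then $Z$ is empty and we take $h=0$.
Otherwise $s<n$.

Let $T:[0,\infty)\to[0,1]$ be smooth, with $T=0$ on $[0,1/8]$ and $T=1$ on
$[1/4,\infty)$. Choose $\varphi\in C_c^\infty(\frac32B)$ equal to $1$ on $B$, and
$\varphi_1\in C_c^\infty(2B)$ equal to $1$ on $\frac32B$. Put
\[
\Psi=\varphi\,[1-T(U)],\qquad\Psi_1=\varphi_1[1-T(U/2)],\qquad v=\chi_A\Psi,
\]
and $F=\{y\in A\cap B:U(y)\le1/8\}$. The estimate for $|(A\cap B)\setminus F|$ is
Chebyshev's inequality. Note that $\Psi_1=1$ wherever $\Psi\ne0$.

The smooth truncation theorem \cite[Theorem 3.3.3]{ah96} shows that, for $s<n$,
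the norm of $T(U)$ in the Bessel potential space of order $s$ is $\ls\|h\|_p$.
This space embeds in $M^{s,p}(\rn)$, so $\|\Psi\|_{M^{s,p}(\rn)}\ls1$. For $s<n$
we also have $|\nabla^aG_s(w)|\ls(1+|w|^{-a})G_s(w)$. Splitting the convolution
at $|w|=\delta\le1$ gives, for integers $1\le a<s$,
\[
|\nabla^aU|\ls\delta^{s-a}\cm h+\delta^{-a}U.
\]
On $\{U\le1\}$ take $\delta=(1+\cm h)^{-1/s}$. With $H=(1+\cm h)\chi_{2B}$, the
chain rule yields
\begin{equation}\label{e3.1}
|\nabla^a\Psi|+|\nabla^a\Psi_1|\ls H^{a/s}\quad(1\le a<s),\qquad\|H\|_p\ls1.
\end{equation}

Since $U$ is lower semicontinuous, $\Psi$ and $\Psi_1$ vanish in a neighborhood
of $\Om\cap\partial A$. Hence the weak derivatives of $\chi_A\Psi$ and
$\chi_A\Psi_1$ in $\Om$ are those of $\Psi$ and $\Psi_1$ multiplied by $\chi_A$.
This gives $\|v\|_{W^{1,sp}(\Om)}\ls1$, by \eqref{e3.1}, and
$\|v\|_{W^{k-1,p}(\Om)}\ls1$. It also completes the proof when $s$ is an integer.

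Let $\sigma=s-k+1<1$. It remains to check the inequality of Definition
\ref{d1.1}(i) for $\chi_A\nabla^{k-1}\Psi$. This is clear for two points in $A$
and for two points outside $A$. Let $y\in A$ and $z\in\Om\setminus A$, and
suppose that $\rho=|y-z|$ is less than half the distance of one of these points
to $\partial\Om$. We may assume that $\nabla^{k-1}\Psi(y)\ne0$. After discarding
a null set, this implies $\Psi(y)\ne0$, and hence $\Psi_1(y)=1$. We apply the
pointwise inequality for Sobolev functions to $\chi_A\Psi_1$ on a ball in $\Om$
containing $y$ and $z$. By \eqref{e3.1} and Jensen's inequality,
\[
1\ls\rho\,[\cm(H^{1/s})(y)+\cm(H^{1/s})(z)]\ls\rho\,[\cm H(y)+\cm H(z)]^{1/s}.
\]
Multiplying $|\nabla^{k-1}\Psi(y)|\ls H(y)^{(k-1)/s}$ by the $\sigma$-th power of
this inequality, we get
\[
|\nabla^{k-1}\Psi(y)|\ls\rho^\sigma[\cm H(y)+\cm H(z)].
\]
Since $\|\cm H\|_p\ls1$, the proof is complete.
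\end{proof}

The following proposition contains the necessity part of Theorem \ref{t1.1}.

\begin{prop}\label{p3.1}
Let $s>1$. If $\Om$ is an $M^{s,p}_\ball$-extension domain or a
$W^{1,sp}$-extension domain, then it satisfies the $(s,p)$-cut condition.
\end{prop}

\begin{proof}
If $\tau\ge c_0$, then \eqref{e1.1} is trivial. Otherwise let $\tau<\tau'\le c_0$
and take $v$ and $F$ from Lemma \ref{l3.2}. Extend $v$ and apply Lemma
\ref{l3.1}, with the parameters $(s,p)$ or $(1,sp)$ respectively. In both cases
\[
\int_F\int_{(\Om\setminus A)\cap B}|y-z|^{-n-sp}\,dy\,dz\ls r^{n-sp}.
\]
Moreover,
\[
\int_{(A\cap B)\setminus F}\int_{\rn}\frac{dy\,dz}{(|y-z|+\tau'r)^{n+sp}}
\ls(\tau')^{sp}r^n(\tau'r)^{-sp}=r^{n-sp}.
\]
This proves \eqref{e1.1} with $\tau'$ in place of $\tau$. Now let
$\tau'\downarrow\tau$.
\end{proof}

\section{Proof of Theorem \ref{t1.1}: sufficiency}\label{s4}

In this section $\Om$ satisfies the hypotheses of Theorem \ref{t1.1} and the
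$(s,p)$-cut condition. Fix $u\in M^{s,p}_\ball(\Om)$. By Lemma \ref{l2.1}, it
suffices to bound $\|u^\sharp\|_p$ by the norm of $u$.

The components of $\nabla u$ have extensions in $M^{s-1,p}(\rn)$. At almost every
$y\in\Om$, the Taylor polynomials of degree $k-2$ of these extensions are the
components of $\nabla T_yu$. Lemma \ref{l2.2} and regularity thus give $g\ge0$ on
$\Om$, with $\|g\|_p\ls\|u\|_{M^{s,p}_\ball(\Om)}$, such that
\begin{equation}\label{e4.1}
D(u-T_yu,B(y,\rho))\le\rho^sg(y)
\end{equation}
for almost every $y\in\Om$ and all $\rho\le1$. For $x\in\Om$ and $0<r\le1/16$,
define
\[
P_{x,r}=\avg_{B_\Om(x,r)}T_yu\,dy,\qquad\Gamma(x,r)=r^s\avg_{B_\Om(x,r)}g,
\]
\[
J(x,r)=\osc(u-P_{x,r},B(x,r)).
\]
The function $J(\cdot,r)$ is Borel measurable, and it measures the jumps of $u$
at scale $r$. Averaging \eqref{e4.1} with $\rho=9r$ gives
\begin{equation}\label{e4.2}
D(u-P_{x,r},B(x,8r))\ls\Gamma(x,r).
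\end{equation}
Let $K$ be a large constant. Put $J^\flat(x,r)=J(x,r)$ if $J(x,r)>K\Gamma(x,r)$,
and $J^\flat(x,r)=0$ otherwise. By \eqref{e4.2} and Lemma \ref{l2.4}, we can fix
$K$ so that
\begin{equation}\label{e4.3}
J^\flat(x,r)>0\quad\Longrightarrow\quad
\dist(y,\Om)\ge\rho_0r\ \text{ for some }y\in B(x,r).
\end{equation}

In the next two lemmas, $B=B(x,R)$ with $x\in\Om$ and $R\le1/16$, and
\[
f=u-P_{x,R},\qquad r_j=2^{-j}R,\qquad B_j(z)=B(z,r_j).
\]
For $z\in(\frac14B)_\Om$ and $2\le j\le\infty$, we put
\[
W_j(z)=\Gamma(x,R)+\sum_{i=2}^j\Gamma(z,r_i).
\]
For finite $j$, regularity gives $W_j(z)\le C_j\Gamma(x,R)$.

\begin{lem}\label{l4.1}
Let $z\in(\frac14B)_\Om$ and $2\le i\le j<\infty$. Then

{\rm(i)} $D(f,B)+\sum_{l=2}^jD(f,B_l(z))\ls W_j(z)$;

{\rm(ii)} $|\osc(f,B_j(z))-J(z,r_j)|\ls W_j(z)$;

{\rm(iii)} if $v$ is $f$, $-f$, or $-|f-t|$ with $t\in\mathbb R$, then
\[
v^+(B_j(z))\le\min\{v^+(B),\,v^+(B_i(z))\}+CW_j(z).
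\]
\end{lem}

\begin{proof}
Apply \eqref{e2.3} and \eqref{e4.2} to the gradients of the consecutive
differences of the polynomials $P_{x,R},P_{z,r_2},\dots,P_{z,r_l}$. This gives
\[
r_l\sup_{B_l(z)}|\nabla(P_{z,r_l}-P_{x,R})|\ls
e_l:=2^{-l}\Gamma(x,R)+\sum_{a=2}^l2^{a-l}\Gamma(z,r_a).
\]
Hence $D(f,B_l(z))\ls e_l$, by \eqref{e4.2} again, and the oscillations of $f$
and of $u-P_{z,r_l}$ on $B_l(z)$ differ by at most $Ce_l$. Since
$\sum_{l=2}^je_l\ls W_j(z)$, we get (i) and (ii). Part (iii) follows from (i) and
Lemma \ref{l2.3}, applied along $B,B_2(z),\dots,B_j(z)$.
\end{proof}

For integers $L\ge5$ and $N\ge8$, put
\[
\Sigma_L(B)=\sum_{j=5}^Lr_j^{-sp}\int_{(\frac1{32}B)_\Om}J(z,r_j)^p\,dz,
\]
\[
X_N(B)=N^{-p}\sum_{j=3}^Nr_j^{-sp}\int_{(\frac14B)_\Om}J^\flat(z,r_j)^p\,dz.
\]
The next lemma is the heart of the proof. What matters is that the coefficient of
$J(x,R)^p$ is independent of $L$ and $N$, and that the coefficient of $X_N(B)$ is
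independent of $N$.

\begin{lem}\label{l4.2}
For all $L\ge5$ and $N\ge\max\{8,Lsp\}$,
\begin{align}
\Sigma_L(B)&\le CR^{n-sp}J(x,R)^p+C_L\int_{B_\Om}g^p,\label{e4.4}\\
\Sigma_L(B)&\le CR^{n-sp}J(x,R)^p+C_LX_N(B)+C_{L,N}R^{n-sp}\Gamma(x,R)^p.
\label{e4.5}
\end{align}
\end{lem}

\begin{proof}
Regularity, the cut condition, \eqref{e2.4} and Lemmas \ref{l2.3} and \ref{l4.1}
are preserved when $\Om$ is dilated by $1/R$. So we may assume that $R=1$. Write
$\Gamma=\Gamma(x,1)$, and note that $\Gamma^p\ls\int_{B_\Om}g^p$. Lemma
\ref{l4.1} gives the crude bound
\[
\Sigma_L(B)\le C_L[J(x,1)^p+\Gamma^p].
\]
This settles the case $J(x,1)=0$. Otherwise, by homogeneity and by adding a
constant to $f$, we may assume that $f^-(B)=0$ and $f^+(B)=1$. In view of the
crude bound, it is then enough to prove that $\Sigma_L(B)\ls1$ in each of the
following two cases:
\[
\text{(A)}\quad\int_{B_\Om}g^p\le\varepsilon_L;\qquad\qquad
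\text{(B)}\quad X_N(B)\le\varepsilon_L\ \text{ and }\ \Gamma\le\varepsilon_{L,N}.
\]
Here $\varepsilon_L$ and $\varepsilon_{L,N}$ are positive numbers that we take as
small as needed. Put
\[
B'=\tfrac1{16}B,\qquad\theta=2^{-Lsp},\qquad
\kappa(y,z)=(|y-z|+2^{-L})^{-n-sp},
\]
so that $\int_{\rn}\kappa(y,z)\,dy\ls\theta^{-1}$. A bar over a function denotes
its truncation to $[-1,2]$.

\smallskip
{\it Step 1: reduction to a double integral.}
Let $w\in(\frac1{32}B)_\Om$ and $5\le j\le L$. Since $\Gamma$ is small, Lemma
\ref{l4.1}(iii) shows that $f^\pm(B_j(w))\in[-1,2]$. So
$\osc(f,B_j(w))=\osc(\bar f,B_j(w))\le3$. By Lemma \ref{l4.1}(ii) and
\eqref{e2.6},
\[
J(w,r_j)^p\ls r_j^{-2n}\int_{B_j(w)\cap\Om}\int_{B_j(w)\cap\Om}
|\bar f(y)-\bar f(z)|\,dy\,dz+C_L\Gamma^p.
\]
Here $B_j(w)\subset B'$. We integrate in $w$, multiply by $r_j^{-sp}$ and sum in
$j$. The sum of $r_j^{-n-sp}$ over those $j\le L$ with $2r_j>|y-z|$ is
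$\ls\kappa(y,z)$. Therefore
\begin{equation}\label{e4.6}
\Sigma_L(B)\ls1+\int_{B'_\Om}\int_{B'_\Om}
|\bar f(y)-\bar f(z)|\,\kappa(y,z)\,dy\,dz.
\end{equation}

\smallskip
{\it Step 2: regularization.}
We define a function $\phi$ on $(\frac14B)_\Om$ such that all the sets
$A_t=\{z\in(\frac14B)_\Om:\phi(z)>t\}$ are open and
\begin{equation}\label{e4.7}
\int_{B'_\Om}|\bar f-\bar\phi|\ls\theta.
\end{equation}

In case (A), let $\phi(z)$ be the mean of $f$ over $B(z,\rho(z))$, where
$\rho(z)=\min\{\eta,\frac12\dist(z,\partial\Om)\}$ and $0<\eta\le1/8$. Then
$\phi$ is continuous. By the Lebesgue differentiation theorem and dominated
convergence, \eqref{e4.7} holds for some $\eta$.

In case (B), let $\phi(z)=f^+(B_{N+2}(z))$. Then $\phi(z)>t$ if and only if
\[
|\{f>t\}\cap B_\Om(z,r_{N+2})|>\alpha|B_\Om(z,r_{N+2})|.
\]
Both sides are continuous in $z$, so $A_t$ is open. By \eqref{e2.4} there is $V$
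with $V=\bar f$ on $(\frac34B)_\Om$ and $\|\nabla V\|_p\ls1$. By \eqref{e2.6} and
regularity,
\[
\int_{B'_\Om}|\bar f-\bar\phi|\ls
\int_{B'}\avg_{B_{N+2}(z)}|V(y)-V(z)|\,dy\,dz\ls2^{-N}\le\theta.
\]

In both cases, \eqref{e4.6}, \eqref{e4.7} and the layer cake formula give
\begin{equation}\label{e4.8}
\Sigma_L(B)\ls1+\int_{-1}^2Q(t)\,dt,\qquad
Q(t)=\int_{A_t\cap B'}\int_{(\Om\setminus A_t)\cap B'}\kappa(y,z)\,dy\,dz.
\end{equation}

\smallskip
{\it Step 3: use of the cut condition.}
Call $t$ admissible if $\{|f-t|<\theta\}$ occupies at most the proportion
$\alpha$ of $B_\Om$. By Fubini's theorem, the other values of $t$ form a set of
measure at most $2\theta/\alpha$. Since $Q(t)\ls\theta^{-1}$ for all $t$, they
contribute at most $C$ to \eqref{e4.8}. Put $Z_t=\Om\cap\partial A_t\cap2B'$. We
claim that
\begin{equation}\label{e4.9}
C_{s,p}(Z_t)\le\theta\qquad\text{for every admissible }t.
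\end{equation}
Given this, \eqref{e2.2} shows that the number $\tau$ associated with $A_t$ and
$B'$ in Definition \ref{d1.2} satisfies $\tau\ls2^{-L}$. The cut condition then
gives $Q(t)\ls1$, and the lemma follows.

To prove \eqref{e4.9}, fix an admissible $t$ and a point $z\in Z_t$. The function
$v=-|f-t|$ satisfies $v^+(B)\le-\theta$. By Lemma \ref{l4.1}(iii),
\begin{equation}\label{e4.10}
\theta\le-v^+(B_j(z))+CW_j(z)\qquad\text{for all }j\ge2.
\end{equation}

\smallskip
{\it Step 4: proof of \eqref{e4.9} in case {\rm(A)}.}
Here $\phi(z)=t$. Choose $j$ with $\rho(z)\le r_j<2\rho(z)$. Then
$B_j(z)\subset\Om$, and the classical Poincar\'e inequality gives
$\avg_{B_j(z)}|f-t|\ls D(f,B_j(z))$. By \eqref{e2.6}, \eqref{e4.10}, Lemma
\ref{l4.1}(i) and \eqref{e2.1},
\[
\theta\ls W_\infty(z)\ls\Gamma+G_s*(g\chi_{B_\Om})(z).
\]
The term $\Gamma$ can be absorbed. Hence
$C_{s,p}(Z_t)\ls\theta^{-p}\varepsilon_L$, which gives \eqref{e4.9} when
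$\varepsilon_L$ is small.

\smallskip
{\it Step 5: proof of \eqref{e4.9} in case {\rm(B)}.}
We have $z\notin A_t$, and there is $z'\in A_t$ with $|z-z'|<r_{N+2}$. Lemma
\ref{l2.3} gives
\[
t<f^+(B_{N+2}(z'))\le f^+(B_N(z))+C_N\Gamma,
\]
\[
t\ge f^+(B_{N+2}(z))\ge f^-(B_{N+2}(z))\ge f^-(B_N(z))-C_N\Gamma.
\]
Therefore $|f-t|\le\osc(f,B_N(z))+C_N\Gamma$ on at least half of $B_N(z)\cap\Om$.
Together with \eqref{e4.10}, this yields
\[
\theta\le\osc(f,B_N(z))+C_N\Gamma.
\]

Let $3\le j\le N-2$ and $w\in B_{j+2}(z)\cap\Om$. Then $w\in\frac14B$ and
$B_{j+2}(z)\subset\frac12B_j(w)$. Lemmas \ref{l4.1} and \ref{l2.3} give
successively
\[
\theta\le\osc(f,B_{j+2}(z))+C_N\Gamma,\qquad
\theta\le\osc(f,B_j(w))+C_N\Gamma,
\]
and $\theta\le J(w,r_j)+C_N\Gamma$. Also $\Gamma(w,r_j)\le C_N\Gamma$. So, if
$\varepsilon_{L,N}$ is small, then $J(w,r_j)\ge\theta/2>K\Gamma(w,r_j)$. In other
words,
\[
B_{j+2}(z)\cap\Om\subset H_j:=
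\{w\in(\tfrac14B)_\Om:\ J^\flat(w,r_j)\ge\theta/2\}.
\]
The function
\[
h=\frac1N\sum_{j=3}^{N-2}r_j^{-s}\chi_{H_j}
\]
does not depend on $z$. By \eqref{e2.1} and regularity,
$G_s*h\gs(N-4)/N\ge1/2$ on $Z_t$. At each point, the sum defining $h$ is
comparable to its largest term, because the numbers $r_j^{-s}$ form a geometric
progression. Hence
\[
C_{s,p}(Z_t)\ls\|h\|_p^p\ls N^{-p}\sum_{j=3}^{N-2}r_j^{-sp}|H_j|
\ls\theta^{-p}X_N(B)\le\theta^{-p}\varepsilon_L.
\]
The implicit constants do not depend on $N$. This gives \eqref{e4.9} when
$\varepsilon_L$ is small, and completes the proof of the lemma.
\end{proof}

\begin{proof}[Proof of the sufficiency in Theorem \ref{t1.1}]
Normalize $\|u\|_{M^{s,p}_\ball(\Om)}=1$, so that $\|g\|_p\ls1$. For $i\ge4$ put
\[
a_i=2^{isp}\int_\Om J(x,2^{-i})^p\,dx,\qquad
b_i=2^{isp}\int_\Om J^\flat(x,2^{-i})^p\,dx,
\]
and let $S_I=\sum_{i=4}^Ia_i$ and $S_I^\flat=\sum_{i=4}^Ib_i$. By \eqref{e2.6},
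\[
J(x,r)\ls\sum_{|\beta|<k}\avg_{B_\Om(x,r)}|\partial^\beta u|.
\]
So $b_i\le a_i\le C_i$ for each $i$. We show that $S_I^\flat$ is bounded
independently of $I$.

\smallskip
{\it Two recursive inequalities.}
Take $R=2^{-i}$ in \eqref{e4.4}, divide by $R^n$, and integrate over $x\in\Om$.
Fubini's theorem and regularity give
\begin{equation}\label{e4.11}
\sum_{j=5}^La_{i+j}\le C_*a_i+C_L,
\end{equation}
where $C_*$ does not depend on $L$.

Next we use \eqref{e4.5}. On its left side we replace $J$ by the smaller function
$J^\flat$, and on its right side we use $J^p\le(J^\flat)^p+K^p\Gamma^p$. By
\eqref{e4.3}, the new left side vanishes unless $x$ belongs to
\[
E_i=\{x\in\Om:\ \dist(y,\Om)\ge\rho_02^{-L-i}\text{ for some }y\in B(x,2^{-i})\}.
\]
Integrating over $E_i$, and enlarging $C_*$ if necessary, we obtain
\begin{equation}\label{e4.12}
\sum_{j=5}^Lb_{i+j}\le C_*b_i+C_LN^{-p}\sum_{j=3}^Nb_{i+j}+C_{L,N}\gamma_i,
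\end{equation}
where
\[
\gamma_i=\int_{E_i}\Big(\avg_{B_\Om(x,2^{-i})}g\Big)^p\,dx.
\]

The numbers $\gamma_i$ are summable. Indeed, let
\[
Y_i=\{y\in\rn:\ \rho_02^{-L-i-1}\le\dist(y,\Om)\le2^{1-i}\}.
\]
No point lies in more than $C_L$ of these sets. If $x\in E_i$, then
$Y_i\cap B(x,2^{1-i})$ contains a ball of radius $\rho_02^{-L-i-1}$. At every
point $y$ of this ball, $\avg_{B_\Om(x,2^{-i})}g\ls\cm g(y)$. Thus
\[
\gamma_i\le C_L2^{in}\int_\Om\int_{Y_i\cap B(x,2^{1-i})}(\cm g)^p\,dy\,dx
\le C_L\int_{Y_i}(\cm g)^p,
\]
and so $\sum_i\gamma_i\le C_L$.

\smallskip
{\it Absorption.}
Fix $L$ with $L-4\ge2C_*+1$, and sum \eqref{e4.11} over $4\le i\le I$. Each $a_l$
with $L+4\le l\le I$ occurs $L-4$ times on the left. Hence
\[
(L-4)(S_I-S_{L+3})\le C_*S_I+C_LI.
\]
Since $S_I$ is finite, it follows that
\begin{equation}\label{e4.13}
S_I^\flat\le S_I\le C_LI.
\end{equation}
In the same way, \eqref{e4.12} gives
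\[
S_I^\flat\le C_LN^{1-p}S^\flat_{I+N}+C_{L,N}.
\]
As $p>1$, we can fix $N$ with $C_LN^{1-p}\le1/2$. Iterating $l$ times, we get
\[
S_I^\flat\le2^{-l}S^\flat_{I+lN}+2C_{L,N}.
\]
By \eqref{e4.13}, the first term on the right tends to zero as $l\to\infty$.
Therefore $\sum_{i\ge4}b_i\ls1$.

\smallskip
{\it Conclusion.}
The function $J^*(x)=\sup_{i\ge4}2^{is}J(x,2^{-i})$ satisfies
\[
J^*(x)\ls\cm g(x)+\Big(\sum_{i\ge4}2^{isp}J^\flat(x,2^{-i})^p\Big)^{1/p},
\]
so $\|J^*\|_p\ls1$. Let $B=B(x,R)$ with $R=2^{-i}$ and $i\ge4$, and let
$f=u-P_{x,R}$. At a Lebesgue point $z\in(\frac14B)_\Om$ of $f$, \eqref{e2.6}
shows that $f^\pm(B_j(z))\to f(z)$ as $j\to\infty$. By Lemma \ref{l4.1}(iii),
\[
|f(z)-f^-(B)|\le J(x,R)+CW_\infty(z)\ls R^s[J^*(x)+\cm g(x)+\cm g(z)].
\]
We average this over $z\in(\frac14B)_\Om$. This estimates the radii $r\le1/64$ in
the definition of $u^\sharp$, and for the larger radii we take $P=0$. We obtain
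\[
u^\sharp\ls J^*+\cm g+\cm(\cm g)+\cm u\qquad\text{on }\Om.
\]
Hence $\|u^\sharp\|_p\ls1$, and Lemma \ref{l2.1} gives the required extension.
Conversely, restriction from $M^{s,p}(\rn)$ to $M^{s,p}_\ball(\Om)$ is clearly
bounded. Theorem \ref{t1.1} is proved.
\end{proof}

\section{Proofs of Corollary \ref{c1.1} and Theorems \ref{t1.2} and
\ref{t1.3}}\label{s5}

We begin by identifying the cut condition in the supercritical range.

\begin{prop}\label{p5.1}
Let $s>1$ and $sp>n$. A $W^{1,p}$-extension domain satisfies the $(s,p)$-cut
condition if and only if it has the local LLC(1) property.
\end{prop}

\begin{proof}
Assume the local LLC(1) property, and let $B,r,A,Z,\tau$ be as in Definition
\ref{d1.2}. If $Z\ne\emptyset$, then $\tau\gs1$ and \eqref{e1.1} is trivial. If
$Z=\emptyset$, then points $y\in A\cap B$ and $z\in(\Om\setminus A)\cap B$ cannot
be joined in $\Om\cap2B$. Since $B(y,r)\subset2B$, we get $|y-z|\ge br$, and
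\eqref{e1.1} follows.

Conversely, assume the cut condition. Let $x\in\Om$ and $r\le1$, and let $A$ be
the component of $B_\Om(x,r)$ containing $x$. For the ball $B=B(x,r/2)$ we have
$Z=\emptyset$ and $\tau=0$. Suppose that $y\in\Om\setminus A$ and
$\rho=|x-y|\le r/4$. The function $\chi_A$ is locally constant in $B_\Om(x,r)$,
so its gradient vanishes there. Lemma \ref{l2.3}, applied along the balls
$B(x,2^{-j}\rho)$, gives $\chi_A^+(B(x,\rho))=1$. Hence
$|A\cap B(x,\rho)|\gs\rho^n$. In the same way,
$|B_\Om(y,\rho)\setminus A|\gs\rho^n$. Both sets lie in $B$, so \eqref{e1.1}
gives $\rho^{n-sp}\ls r^{n-sp}$. Since $sp>n$, this means that $\rho\gs r$. Thus
$B_\Om(x,br)\subset A$ for a fixed $b>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1.1}]
Since $M^{k,p}_\ball(\Om)=W^{k,p}(\Om)$, part (i) follows from Theorem \ref{t1.1}
by induction on $k$. Part (ii) follows from (i) and Proposition \ref{p5.1}. If
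$p>n/2$, there is no integer $k$ with $2\le k\le n/p$, which gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}]
Let $\Phi:\Om\to\Om'$ be a $\Lambda$-bi-Lipschitz homeomorphism, $\Lambda\ge1$.
By \cite[Theorem 8]{hkt08}, $\Om'$ is a $W^{1,p}$-extension domain. By Corollary
\ref{c1.1}(i), it remains to show that the $(s,p)$-cut condition passes from
$\Om$ to $\Om'$.

Let $B'$ be a ball of radius $r\le1$ centered in $\Om'$, let $A'\subset\Om'$ be
open, and let $Z'$ and $\tau'$ be the corresponding cut and number. Put
$A=\Phi^{-1}(A')$ and $\rho=r/(2\Lambda)$. Choose a maximal $\rho/2$-separated
subset $\{x_i\}$ of $\Phi^{-1}(B'\cap\Om')$, and let $B_i=B(x_i,\rho)$. The
number of these balls is bounded in terms of $n$ and $\Lambda$.

We have $\Phi(2B_i\cap\Om)\subset2B'$. Since $\Phi$ is a homeomorphism, it
follows that $\Om\cap\partial A\cap2B_i\subset\Phi^{-1}(Z')$. By \eqref{e2.2},
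the number $\tau_i$ associated with $A$ and $B_i$ satisfies $\tau_i\ls\tau'$.

In the integral \eqref{e1.1} for $A'$ and $B'$, the pairs with
$|y-z|\ge\rho/(2\Lambda)$ contribute at most $Cr^{n-sp}$. For each remaining
pair, $\Phi^{-1}(y)$ and $\Phi^{-1}(z)$ lie in a common ball $B_i$. By a change
of variables, these pairs contribute at most
\[
C\sum_i\int_{A\cap B_i}\int_{(\Om\setminus A)\cap B_i}
\frac{dy\,dz}{(|y-z|+\tau_i\rho)^{n+sp}}\ls r^{n-sp}.
\]
So $\Om'$ satisfies the $(s,p)$-cut condition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.3}]
For $2\le k\le m$, the $W^{1,kp}$-extension property implies the $(k,p)$-cut
condition, by Proposition \ref{p3.1}. Since $\Om$ is also a $W^{1,p}$-extension
domain, Corollary \ref{c1.1}(i) shows that it is a $W^{m,p}$-extension domain.
The second assertion follows at once.
\end{proof}

\end{document}
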